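# Critical points of the Hermitian two matrix model with polynomial potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the singular behavior of the Hermitian two matrix model for arbitrary real polynomial potentials. The two matrix model is widely expected to have a critical point for every $(p,q)$ minimal model. Our main result is that for the probability measure on Hermitian matrices the $(p,q)$ critical points that occur are exactly $(2,4k+1)$ and $(3,5)$. In particular no unitary minimal model occurs. We also give an explicit list containing every exponent with which a limiting eigenvalue density can vanish, and we find the exponents $5/3$ and $3/2$ for explicit even quartic potentials. The proof rests on a decomposition of the spectral curve that follows from positivity and the loop equations.

## 1 Introduction and statement of results

### 1.1 Hermitian two matrix model

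We study pairs of $n\times n$ Hermitian matrices with distribution
$$
\frac1{Z_n}\exp\big(-n\operatorname{Tr}(V(M_1)+W(M_2)-\tau M_1M_2)\big)\,dM_1\,dM_2, \tag{1.1}
$$
where $\tau\in\mathbb R\setminus\{0\}$ and $V,W$ are real polynomials of even degree with positive leading coefficients. By rescaling $M_2$ we take $\tau=1$. Unless we say otherwise both degrees are at least four. No symmetry or convexity is assumed.

Guionnet [15] proved that the empirical eigenvalue distributions of $M_1$ and $M_2$ converge almost surely to compactly supported measures $\mu$ and $\nu$. Our aim is to determine which singularities these limits can have.

### 1.2 Background

Much of the interest in (1.1) comes from two-dimensional quantum gravity. The critical points of the one matrix model give the $(2,q)$ minimal models. Douglas [8] and Daul, Kazakov and Kostov [6] argued that two matrices are enough to obtain every $(p,q)$ model. The critical point of the $(p,q)$ model is a singularity $u^p=v^q$ of the spectral curve, see [2].

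These arguments are formal. They do not decide whether the probability measure (1.1) has such critical points. Some of the potentials in [6] are bounded below, and it was proposed there that they define the unitary models $(m,m+1)$, $m$ even, non-perturbatively. The Ising point $(3,4)$ was treated rigorously by Duits, Hayford and Lee [10], but for an analytic continuation of the integral.

For one matrix the answer is classical [7, 19]. The density vanishes with exponent $2k+\frac12$ at an endpoint and with an even exponent at an interior point. For two matrices, Duits and Kuijlaars [11] and Duits, Kuijlaars and Mo [12] analyzed the case of even $V$ and even quartic $W$. The paper [12] is our starting point. It recalls the expectation about minimal models and discusses a number of singular cases. Among them are Pearcey points and a multi-critical point with exponent $\frac12$, which was then studied in [9].

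The closest earlier classifications concern two limiting situations. Claeys, Kuijlaars, Liechty and Wang [5] treated Gaussian perturbations of singular one matrix models, which amounts to one quadratic potential. Martínez-Finkelshtein and Silva [20] treated the external source model with two eigenvalues, and their list of possible exponents contains $\frac53$.

### 1.3 Loop equations and spectral curve

For a non-commutative polynomial $F$ in $A$ and $B$, let $\partial_AF$ be the free difference quotient. On a monomial it is $\partial_AF=\sum_{F=F_1AF_2}F_1\otimes F_2$.

**Definition 1.1.** Let $V,W$ be any real polynomials of degree at least three. A *positive solution* is a pair of self-adjoint elements $A,B$ of a $C^*$-algebra with a tracial state $\operatorname{tr}$ such that for every $F$
$$
\operatorname{tr}\big((V'(A)-B)F\big)=(\operatorname{tr}\otimes\operatorname{tr})\,\partial_AF,\qquad 
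\operatorname{tr}\big((W'(B)-A)F\big)=(\operatorname{tr}\otimes\operatorname{tr})\,\partial_BF. \tag{1.2}
$$

By [16, Section 2], the matrices in (1.1) almost surely have bounded norms, and every limit point of their joint moments satisfies (1.2). Thus (1.1) gives a positive solution in which $A$ and $B$ have distributions $\mu$ and $\nu$. The definition also allows metastable solutions, and it is the setting of the matrix bootstrap [17].

For any positive solution, let $\mu,\nu$ denote the distributions of $A,B$, and put
$$
\xi(x)=V'(x)-\int\frac{d\mu(s)}{x-s},\qquad \eta(y)=W'(y)-\int\frac{d\nu(s)}{y-s}.
$$
The points $(x,\xi(x))$ and $(\eta(y),y)$ lie on one irreducible algebraic curve (Lemma 2.1). This is the *spectral curve*. We regard $x$ and $y$ as meromorphic functions on its compact Riemann surface $\mathcal R$.

A point $P\in\mathcal R$ is *singular* if $dx$ and $dy$ both vanish there. Let $p\ge2$ be the smaller of the orders of $x-x(P)$ and $y-y(P)$. Choose a local coordinate $\zeta$ in which the function of order $p$ equals $\zeta^p$. Let $q$ be the first exponent in the expansion of the other function that is not divisible by $p$. We call $(p,q)$ the *type* of $P$.

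### 1.4 Classification of singular points

**Theorem 1.2.** *For any positive solution, $x$ and $y$ are real at every singular point, and the type of the point is one of*
$$
(2,q),\qquad (3,q)\text{ with } q \text{ even},\qquad (3,5),\qquad (4,6).
$$

**Theorem 1.3.** *For any positive solution, $\mu$ is supported on finitely many intervals. It has a continuous density, which is real analytic where it is positive. Let $x_0$ be a point of the support where the density vanishes. On each side of $x_0$ that lies in the support, the density is asymptotic to $C|x-x_0|^\gamma$ for some $C>0$, with the following possibilities for $\gamma$.*

*(a) If $x_0$ is an endpoint, then $\gamma=r/2$ with $r$ odd, or $\gamma=r/3$ with $r$ even and not divisible by $3$.*

*(b) If $x_0$ is an interior point, then either the two exponents are equal and belong to*
$$
\{\tfrac13,\ \tfrac25,\ \tfrac53\}\cup\{2,4,6,\dots\},
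$$
*or they form, in some order and with $r$ odd, one of the pairs*
$$
(\tfrac12,\tfrac r2),\ r\ge1,\qquad (\tfrac32,\tfrac r2),\ r\ge3,\qquad (\tfrac12,\tfrac r4),\ r\ge3,\qquad (\tfrac32,\tfrac r4),\ r\ge7 .
$$

### 1.5 Minimal models

We return to (1.1). In that case the periods of $y\,dx$ are purely imaginary (Section 4.3), so that
$$
\Lambda=\operatorname{Re}\int y\,dx
$$
is single-valued on $\mathcal R$.

**Definition 1.4.** Let $p<q$ be coprime. A *$(p,q)$ critical point* is a singular point $P$ of type $(p,q)$ such that no other point of $\mathcal R$ has the same values of $x$, $y$ and $\Lambda$.

The last condition holds in particular if the plane curve has the singularity $u^p=v^q$ at $(x(P),y(P))$. It also allows a crossing with another branch on which $\Lambda$ is different. Our main result is the following.

**Theorem 1.5.** *Consider the models (1.1), where one of the potentials may also be quadratic.*

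*(a) A $(p,q)$ critical point occurs for some $V$ and $W$ if and only if $(p,q)=(3,5)$ or $(p,q)=(2,4k+1)$ with $k\ge1$.*

*(b) Whether or not other branches pass through it, no singular point has type $(3,4)$, and none has a coprime type $(p,q)$ with $p\ge4$. In particular the exponent $\frac43$ does not occur in Theorem 1.3.*

So the second Hermitian matrix adds exactly one minimal model to those of the one matrix model. Pure gravity, the Ising model and all higher unitary models are absent. This applies in particular to the stable potentials of [6].

### 1.6 Critical quartic potentials

The point $(3,5)$ already occurs within the class of models considered in [12].

**Theorem 1.6.** *Let $0<c\le1$ and take in (1.1)*
$$
\tau=\frac1{3(1+c)},\qquad V(x)=\tau\Big(\frac{x^4}4-\frac{3+c}2x^2\Big),\qquad W(y)=\frac\tau c\Big(\frac{y^4}4-\frac{1+3c}2y^2\Big).
$$
*(a) If $c<1$, the model has a $(3,5)$ critical point, and the density of $\mu$ vanishes like $|x|^{5/3}$ at the origin.*

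*(b) If $c=1$, there are two conjugate singular points of type $(2,3)$ with $x=y=0$, and the density of $\mu$ vanishes like $|x|^{3/2}$ on both sides of the origin.*

Part (b) shows that the last condition in Definition 1.4 is needed for Theorem 1.5(a). In the formal limit $c\to0$ one obtains a quartic external source model of the kind studied in [4].

### 1.7 About the proofs

In Section 2 we show that one half of $\mathcal R$ consists of two half planes and a third region, which embeds in a strip. The picture goes back to Matytsin [21], and it is analogous to the liquid region of Kenyon and Okounkov [18]. We derive it from (1.2) and a theorem of Biane [3]. The three regions can fit around a point in only a few ways, and this gives Theorems 1.2 and 1.3 in Section 3.

Section 4 connects $\mathcal R$ with Guionnet's variational problem. The resulting inequalities remove the unstable points in Section 5. Theorem 1.6 is proved in Section 6.

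We do not prove that every exponent in Theorem 1.3 occurs, and we do not study local eigenvalue statistics. Our results do not restrict formal or complex matrix integrals, except when their limits are positive solutions.

## 2 A Riemann surface

In Sections 2 and 3, $(A,B)$ is any positive solution. We put $d_1=\deg V'\ge2$ and $d_2=\deg W'\ge2$.

### 2.1 Consequences of the loop equations

By expansion at infinity and analytic continuation, (1.2) also holds when $F$ contains resolvents. We write
$$
a=(x-A)^{-1},\qquad b=(y-B)^{-1},\qquad v=(V'(x)-V'(A))\,a .
$$
Then $\partial_Aa=a\otimes a$, and $v$ is a polynomial in $x$ of degree $d_1-1$ with the same leading coefficient as $V'$. The first lemma is the master loop equation of Eynard [13, 14].

**Lemma 2.1.** *There is an irreducible real polynomial $E$ with $E(x,\xi(x))=E(\eta(y),y)=0$. It has degree $d_1+1$ in $x$ and degree $d_2+1$ in $y$, both with constant leading coefficient. The functions $x,y$ have two poles $\infty_1,\infty_2$ on $\mathcal R$, of orders $(1,d_1)$ and $(d_2,1)$.*

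*Proof.* The first equation in (1.2) with $F=ab$ gives
$$
(\xi(x)-y)(1-\operatorname{tr}ab)=V'(x)-y-\operatorname{tr}(vb).
$$
Hence $E=(\xi(x)-y)(\eta(y)-x)(1-\operatorname{tr}ab)$ is a polynomial in $x$ of degree $d_1+1$ with constant leading coefficient. The corresponding statement in $y$ holds by symmetry, so $E$ is a polynomial.

For large $x$ its roots are $\xi(x)$ and the $d_2$ large solutions of $\eta(y)=x$. The latter are permuted cyclically around infinity. If $E$ were reducible, $\xi$ would therefore be a polynomial, which it is not. The two cycles of roots give the two poles. ∎

It follows that $\xi$ is algebraic and locally bounded. So $\mu$ has the continuous density $\frac1\pi\operatorname{Im}\xi(x+i0)$, supported on finitely many intervals.

For $s>0$ and $\omega\notin\mathbb R$ we now put
$$
R=(\omega-A-sB)^{-1},\qquad g=\operatorname{tr}R,\qquad z=\omega+sg,\qquad K=\operatorname{tr}(Ra).
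$$

**Lemma 2.2.** *(a) The function*
$$
\Pi_\omega(x)=(x+s\xi(x)-z)(1-sK) \tag{2.1}
$$
*is a polynomial in $x$ of degree $d_1$. The sum of its roots is $sg$ plus a real number that does not depend on $\omega$.*

*(b) If $z$ is real, then $\Pi_\omega/\Pi_{\bar\omega}$ is a rational function of degree at most one.*

*Proof.* (a) Take $F=Ra$ in the first equation of (1.2). The right-hand side is $(g+\operatorname{tr}a)K$. On the left we use $sBR=(\omega-A)R-1$. This gives
$$
(x+s\xi(x)-z)K=s\operatorname{tr}(Rv)+g-\operatorname{tr}a .
$$
Therefore $\Pi_\omega(x)=sV'(x)+x-z-sg-s^2\operatorname{tr}(Rv)$, and (a) follows.

(b) A prime means that $\omega$ is replaced by $\bar\omega$. Let $m=\operatorname{tr}(AR)$ and $T=\operatorname{tr}(ARaR')$. Take $F=[A,RaR']$ in the first equation of (1.2). The left-hand side is $\operatorname{tr}([A,B]RaR')$, and
$$
s\operatorname{tr}([A,B]RaR')=(\omega-\bar\om)T+x(K-K')-(g-g').
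$$
Since $\partial_A(RaR')=R\otimes RaR'+Ra\otimes aR'+RaR'\otimes R'$, the right-hand side is
$$
(m-m')\frac{K-K'}{\bar\omega-\omega}-(g-g')T+g'K-gK' .
$$
In the resulting identity $T$ has the coefficient $z-\bar z=0$. With $\sigma=s(m-m')/(\bar\omega-\omega)$, the remaining terms can be written as
$$
(1-sK)(x-\sigma-sg')=(1-sK')(x-\sigma-sg).
$$
In view of (2.1) this proves (b). ∎

### 2.2 Decomposition of $\mathcal R$

Complex conjugation acts on $\mathcal R$, and we denote it by $*$. Its fixed points are called *real points*.

Let $\mathsf X\subset\mathcal R$ be the image of the upper half plane under $x\mapsto(x,\xi(x))$. Let $\mathsf Y$ be the image of the lower half plane under $y\mapsto(\eta(y),y)$. Then $\mathsf X$ is a component of $\{\operatorname{Im}x>0\}$ on which $x$ is injective, and $\mathsf Y$ is a component of $\{\operatorname{Im}y<0\}$ on which $y$ is injective. Finally, put
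$$
\mathsf L=\{\operatorname{Im}x<0<\operatorname{Im}y\}\setminus(\mathsf X^*\cup\mathsf Y^*),\qquad z_s=x+sy .
$$
The set $\mathsf L$ is open.

**Proposition 2.3.** *(a) The sets $\mathsf X,\mathsf L,\mathsf Y$ and their conjugates are pairwise disjoint. They cover all points where neither $x$ nor $y$ is real.*

*(b) For $s>0$ and $z\in\mathbb R$, the equation $z_s(P)=z$ has at most one solution in $\mathsf L$, counted with multiplicity.*

*Proof.* By [3], the map $\omega\mapsto\omega+sg(\omega)$ has a holomorphic right inverse $\omega(z)$ that maps the upper half plane into itself and extends continuously to the real line. We put $\omega(\bar z)=\overline{\omega(z)}$ for $\operatorname{Im}z>0$.

*Step 1.* Every component of $z_s^{-1}(\mathbb C\setminus\mathbb R)$ has a pole of $z_s$ in its closure. Let $\mathcal A_s$ be the union of the components adjacent to $\infty_1$, and $\mathcal B_s$ the union of those adjacent to $\infty_2$.

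By (2.1), the holomorphic function $P\mapsto\Pi_{\omega(z_s(P))}(x(P))$ vanishes near $\infty_1$. Hence it vanishes on $\mathcal A_s$. Since $x$ separates the points of a generic fiber of $z_s$, the set $\mathcal A_s$ covers each half plane at most $d_1$ times. The pole $\infty_1$ already accounts for $d_1$ sheets. Thus $\mathcal A_s\cap\mathcal B_s=\emptyset$, and
$$
\Pi_{\omega(z)}(x)=\text{const}\prod_{P\in\mathcal A_s,\ z_s(P)=z}(x-x(P)),\qquad z\notin\mathbb R. \tag{2.2}
$$

*Step 2.* Let $P\in\mathsf X\cup\mathsf X^*$ with $z_s(P)\notin\mathbb R$. By (2.1) and (2.2), some point of $\mathcal A_s$ has the same coordinates $(x,y)$ as $P$. Apart from finitely many $P$, that point is $P$ itself. As $\mathcal A_s$ is a union of components, $P\in\mathcal A_s$ without exception.

Interchanging $A$ and $B$, we find that $P\in\mathsf Y\cup\mathsf Y^*$ implies $P\in\mathcal B_s$ whenever $z_s(P)\notin\mathbb R$. This proves the disjointness in (a).

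*Step 3.* A point $P\in\mathcal A_s$ can be joined to $\infty_1$ by a path along which $|x|+|y|\le C|\operatorname{Im}z_s|$. So $P\in\mathcal A_{s'}$ for $s'$ near $s$. The same holds for $\mathcal B_s$.

Now let $P$ lie outside the four half planes, with $x$ and $y$ non-real. Its component of $x^{-1}(\mathbb C\setminus\mathbb R)$ is adjacent to $\infty_2$. The same argument then shows that $P\in\mathcal B_s$ for small $s$. By symmetry $P\in\mathcal A_s$ for large $s$. Hence $\operatorname{Im}z_s(P)$ vanishes at some $s=s(P)>0$, and $P\in\mathsf L\cup\mathsf L^*$. This completes (a). It also shows that
$$
P\in\mathcal A_s\iff s>s(P),\qquad P\in\mathsf L\cup\mathsf L^*. \tag{2.3}
$$

*Step 4.* Let $z$ tend to a real value from above in (2.2), and consider the non-real roots of the limit. Those that come from $\mathsf X\cup\mathsf X^*$ occur in conjugate pairs. By Step 2 and (2.3), the others are exactly the values $x(P)$ at the solutions $P\in\mathsf L$ of $z_s(P)=z$, with multiplicity. These values lie in the lower half plane.

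By Lemma 2.2(a), their imaginary parts add up to $-\operatorname{Im}\omega(z)$. So there are none if $\omega(z)$ is real. If $\omega(z)$ is not real, their number is the degree of $\Pi_\omega/\Pi_{\bar\omega}$, which is at most one by Lemma 2.2(b). ∎

Consider a point outside $\mathsf Y^*$ at which $x$ is real and $\operatorname{Im}y>0$. By (a), the nearby points with $\operatorname{Im}x>0$ belong to $\mathsf X$. Since $x$ is injective on $\mathsf X$, it is a local coordinate there. The other side belongs to $\mathsf L$, because $\operatorname{Im}y\le0$ on the boundary of $\mathsf X^*$.

These points form the *$x$-cuts*. They correspond to the real $x$ at which the density of $\mu$ is positive, and that density is therefore real analytic there. Likewise the *$y$-cuts* separate $\mathsf L$ from $\mathsf Y$. On them $y$ is a real local coordinate and $\operatorname{Im}x<0$.

Let $\mathcal R_+$ be the union of $\mathsf X$, $\mathsf L$, $\mathsf Y$ and the cuts.

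**Corollary 2.4.** *The open sets $\mathcal R_+$ and $\mathcal R_+^*$ are disjoint. They contain every finite point where $x$ or $y$ is non-real, and they contain no singular point.*

*Proof.* It remains only to note that $dz_{s(P)}\ne0$ at $P\in\mathsf L$, by Proposition 2.3(b). ∎

## 3 Proofs of Theorems 1.2 and 1.3

Let $P$ be a point where $x$ and $y$ are both real. Translating $A$ and $B$, we may assume that $x(P)=y(P)=0$. Let $k$ and $l$ be the orders of $x$ and $y$ at $P$. All angles in this section are measured in units of $\pi$.

### 3.1 Classification into cases

If $P$ is a real point, we take a real local coordinate $\zeta$ for which the upper half disk lies in $\mathcal R_+$. Otherwise we replace $P$ by $P^*$ if necessary, so that a punctured disk lies in $\mathcal R_+$.

The cuts divide the half disk or the disk into sectors. Reading their labels counterclockwise gives a word in the letters $\mathsf X,\mathsf L,\mathsf Y$. The word is cyclic if $P$ is not real. By Section 2.2 it obeys three rules.

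1. The letter $\mathsf L$ alternates with the other letters. Each of $\mathsf X$ and $\mathsf Y$ occurs at most once.
2. An $\mathsf X$-sector has angle $1/k$, and a $\mathsf Y$-sector has angle $1/l$. An $\mathsf L$-sector has an angle between $0$ and $\min(1/k,1/l)$.
3. An $\mathsf L$-sector that is not adjacent to $\mathsf Y$ has $x$ real on both sides. So its angle is $1/k$, and $l\le k$. The same holds with the roles of $x$ and $y$ interchanged.

At a real point, $\operatorname{Im}y$ has the same sign at the two ends of the half disk exactly when $l$ is odd. The substitution $(A,B)\mapsto(-A,-B)$ reverses the word, and interchanging $A$ and $B$ interchanges $\mathsf X$ and $\mathsf Y$. Up to these symmetries we have the following cases. The last two rows are the cyclic words.

| Word | Conditions | $(k,l)$ |
|---|---|---|
| $\mathsf X$ | $1/k=1$ | $k=1$ |
| $\mathsf L$ | $1/k=1/l=1$ | $(1,1)$ |
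| $\mathsf{XL}$ | $2/k=1$, $l\le k$ | $(2,1),(2,2)$ |
| $\mathsf{LXL}$ | $3/k=1$, $l\le k$, $l$ odd | $(3,1),(3,3)$ |
| $\mathsf{XLY}$, say $l\le k$ | $1/k+1/l\le1\le2/k+1/l$ | $(2,2),(3,2),(4,2),(3,3)$ |
| $\mathsf{LXLY}$ | $2/k+1/l\le1\le3/k+1/l$, $l\le k$, $l$ even | $(4,2),(5,2),(6,2),(4,4)$ |
| $\mathsf{LXLYL}$ | $4/k\le1\le5/k$, $k=l$ odd | $(5,5)$ |
| $(\mathsf{XL})$ | $2/k=2$, $l\le k$ | $(1,1)$ |
| $(\mathsf{XLYL})$, say $l\le k$ | $2\le3/k+1/l$ | $(1,1),(2,1),(3,1),(2,2)$ |

### 3.2 Proof of Theorem 1.2

By Corollary 2.4 and the table, only the cases with $k=l\ge3$ remain. In each of them the $\mathsf L$-sectors have the full angle $1/k$. Thus $y\sim-\kappa x$ with $\kappa>0$, and $z=x+y/\kappa$ has some order $m>k$.

The function $z$ is real on arcs that leave $P$ in the directions $j/m$, and its sign alternates with $j$. By Proposition 2.3(b),
$$
\mathsf L\text{ contains at most one such arc with }z>0\text{ and at most one with }z<0. \tag{3.1}
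$$

*Word $\mathsf{LXL}$, $k=3$.* The $\mathsf L$-sectors are $(0,\frac13)$ and $(\frac23,1)$. They contain the arcs $j=1$ and $j=m-1$, so $m$ is odd. They cannot also contain the arc $j=2$, so $m\le6$. Hence $m=5$ and the type is $(3,5)$.

*Word $\mathsf{XLY}$, $k=3$.* Take $x=\zeta^3$ and write $y=h(x)+c\zeta^q+\cdots$, where $h$ is a real polynomial with $h'(0)=-\kappa$, and $3\nmid q$. The imaginary part of $y-h(x)$ is positive on the $x$-cut. On the $y$-cut it has the sign of $\operatorname{Im}x$, which is negative. Thus
$$
c\sin\frac{\pi q}3>0>c\sin\frac{2\pi q}3, \tag{3.2}
$$
and $q$ is even.

*Word $\mathsf{LXLY}$, $k=4$.* The $\mathsf L$-sectors are $(0,\frac14)$ and $(\frac12,\frac34)$. They contain the arcs $j=1,3$ if $m=5$, the arcs $j=1,5$ if $m=7$ or $8$, and at least three arcs if $m\ge9$. By (3.1) we have $m=6$, and the type is $(4,6)$.

*Word $\mathsf{LXLYL}$.* Each of the three $\mathsf L$-sectors has angle $\frac15>\frac1m$ and so contains an arc. This contradicts (3.1). ∎

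### 3.3 Proof of Theorem 1.3

The first assertions were proved in Section 2. Let $P$ be the boundary point of $\mathsf X$ with $x(P)=x_0$, and normalize so that $x=\pm\zeta^k$. The $x$-cuts are then straight rays, and the density is $\frac1\pi\operatorname{Im}y$. Its exponent on a ray is $r/k$, where $\zeta^r$ is the first term of $y$ that is non-real on the ray.

*Endpoints.* Here $P$ is real, and we may assume that the word starts with $\mathsf X$. The cut has direction $1/k$.

- If $k=2$, the exponent is $r/2$ with $r$ odd.
- If $k=3$, it is $\frac23$ for $l=2$. For $l=3$ it is $q/3$ with $q$ even, by (3.2).
- If $k=4$, it is $\frac12$ for $l=2$. For $l=4$ it is $\frac32$, since $m=6$.

*Interior points with $P$ real.* The cuts have directions $1/k$ and $2/k$.

- For $(k,l)=(3,1),(3,3),(5,2),(6,2)$ both exponents are $\frac13,\frac53,\frac25,\frac13$, respectively.
- For $(4,2)$ and $(4,4)$ the first ray gives $\frac12$ and $\frac32$, respectively. The second ray gives $r/4$, where $r$ is the first odd exponent of $y$. We have $r\ge3$ for $(4,2)$ and $r\ge7$ for $(4,4)$.

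*Interior points with $P$ not real.* If $k=1$, the density is analytic and non-negative, so its order is even. If $k=3$, then $l=1$ and both $\mathsf L$-sectors have angle $\frac13$. Both exponents are then $\frac13$.

Finally let $k=2$ and $x=\zeta^2$, so that the cuts have directions $0$ and $\frac12$. If $l=2$, the two $\mathsf L$-sectors are opposite and have angle $\frac12$. So $y\sim-\kappa x$ and (3.1) applies. An even $m$ gives two arcs of equal sign, and $m\ge5$ gives at least four arcs. Hence $m=3$.

Thus, up to a real multiple of $x$, the leading term of $y$ is $c\zeta$ or $c\zeta^3$. It is non-real on at least one of the two cuts, and by symmetry we may assume that this is the cut in direction $\frac12$. The exponent there is $\frac12$ or $\frac32$.

On the positive $\zeta$-axis the exponent is $r/2$, where $r$ is the index of the first non-real coefficient of $y$. On the negative $\zeta$-axis $x$ is real, and this axis is not an $x$-cut. It therefore lies in $\mathsf Y$, where $\operatorname{Im}y<0$. So $r$ is odd. ∎

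## 4 The variational problem

From now on the positive solution is the one that comes from (1.1).

### 4.1 Guionnet's theorem

Let $I$ denote the logarithmic energy. Consider weakly continuous paths $(\rho_t)_{0\le t\le1}$ of probability measures, with densities $\rho(t,z)$ for $0<t<1$, and velocity fields $u$ such that $\partial_t\rho+\partial_z(\rho u)=0$. Put
$$
\begin{aligned}
J(\rho,u)={}&\int\Big(V(x)-\frac{x^2}2\Big)d\rho_0+\int\Big(W(y)-\frac{y^2}2\Big)d\rho_1+\frac{I(\rho_0)+I(\rho_1)}2\\
&+\frac12\iint\Big(u^2+\frac{\pi^2}3\rho^2\Big)\rho\,dz\,dt .
\end{aligned}
$$
We use the following result from [15, Theorem 1.1 and Section 2].

*The functional $J$ has a unique minimizer. Its measures are supported in a fixed compact set, and its endpoints are $\rho_0=\mu$ and $\rho_1=\nu$.*

### 4.2 The flow

Put $f=y-x$ and $S=[0,1]\times\mathbb R$. For $P$ in $\mathsf L$ or on a cut there is a unique $(t,z)\in S$ with
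$$
x(P)+tf(P)=z. \tag{4.1}
$$
The $x$-cuts have $t=0$ and the $y$-cuts have $t=1$. By Proposition 2.3(b) and the implicit function theorem, $P\mapsto(t,z)$ is a diffeomorphism onto a bounded, relatively open, semialgebraic set $\Omega\subset S$.

On $\Omega$ we write $f=u+i\pi\rho$, and outside $\Omega$ we put $\rho=0$. The closure of $\mathsf L$ contains no pole, so $u$ is bounded. At boundary points of $\mathsf L$ that are not on a cut, $f$ is real. So $\rho$ is continuous on $S$. Its restrictions to $t=0$ and $t=1$ are the densities of $\mu$ and $\nu$.

From (4.1) we get
$$
f\,dz-\tfrac12f^2\,dt=y\,dx+\tfrac12\,d(tf^2-x^2), \tag{4.2}
$$
so this form is closed on $\Omega$. Its imaginary part gives the continuity equation, which holds weakly on $S$ because $\rho$ vanishes on $\partial\Omega$. Its real part gives
$$
\partial_tu+u\,\partial_zu=\pi^2\rho\,\partial_z\rho. \tag{4.3}
$$

The function $H(t,z)=\int_{-\infty}^z\rho$ is $C^1$, and its gradient vanishes on the semialgebraic set $S\setminus\Omega$. So $H$ takes only finitely many values on that set, and we call them exceptional. Every other level set $\{H=\alpha\}$ is a curve $z=Q(t,\alpha)$, $0\le t\le1$, that lies in $\Omega$ and has slope $u$. We call these curves *flow lines*. They are disjoint, and their union is dense in $\Omega$.

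**Lemma 4.1.** *The pair $(\rho,u)$ is the minimizer of $J$.*

*Proof.* The minimizer has the same endpoints, so we only compare the last terms of $J$. Let $\tilde Q(t,\cdot)$ be its quantile function. Then $\delta=\tilde Q-Q$ is bounded and vanishes for $t=0,1$.

For $(\rho,u)$ the last term of $J$ is $\frac12\iint(Q_t^2+\frac{\pi^2}3Q_\alpha^{-2})\,d\alpha\,dt$. For the minimizer it is at least the same expression in $\tilde Q$, see [1, Theorem 8.3.1]. The integrand is convex, and the singular part of the measure $d_\alpha\tilde Q$ is non-negative. So on a compact $\alpha$-interval without exceptional values the difference is at least
$$
\iint Q_t\delta_t\,d\alpha\,dt-\frac{\pi^2}3\iint\rho^3\,d_\alpha\delta\,dt .
$$
By (4.3) we have $Q_{tt}=\frac{\pi^2}3\partial_\alpha\rho^3$. Integration by parts therefore leaves only boundary terms.

When the intervals exhaust $(0,1)$, these terms tend to $\frac{\pi^2}3\sum_j\int[\rho^3\delta]_{\alpha_j-}^{\alpha_j+}dt$, where the $\alpha_j$ are the exceptional values in $(0,1)$. For each $t$, either $\rho=0$ on both sides of $\alpha_j$, or $Q$ is continuous there and $\delta$ can only jump upwards. So the sum is non-negative. ∎

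### 4.3 Variational inequalities

Define
$$
\Phi_0(x)=V(x)-\frac{x^2}2-\int\log|x-s|\,d\mu(s),\qquad \Phi_1(y)=W(y)-\frac{y^2}2-\int\log|y-s|\,d\nu(s).
$$
For a Lipschitz path $z=\gamma(t)$ in $S$, let
$$
\mathcal S(\gamma)=\frac12\int\big(\dot\gamma^2+\pi^2\rho(t,\gamma)^2\big)\,dt .
$$

**Lemma 4.2.** *There are a continuous function $\psi$ on $S$ and a constant $\lambda$ with the following properties.*

*(a) The increase of $\psi$ along any path $\gamma$ is at most $\mathcal S(\gamma)$, with equality along flow lines.*

*(b) We have $\psi(0,\cdot)=\Phi_0$ and $\psi(1,\cdot)\ge\lambda-\Phi_1$, with equality on the support of $\nu$.*

*(c) On $\Omega$ we have $d\psi=\operatorname{Re}(f\,dz-\frac12f^2dt)$.*

*Proof.* For a path on $[0,1]$ put $\mathcal C(\gamma)=\Phi_0(\gamma(0))+\mathcal S(\gamma)+\Phi_1(\gamma(1))$, and let $\lambda=\int_0^1\mathcal C(Q(\cdot,\alpha))\,d\alpha$.

Take a smooth bump of mass one that moves rigidly along $\gamma$. Mix it with $(\rho,\rho u)$, with weights $\varepsilon$ and $1-\varepsilon$. The kinetic term of $J$ is convex under mixing, and the other terms are differentiable in $\varepsilon$. Letting first $\varepsilon$ and then the width of the bump tend to zero, we obtain $\mathcal C(\gamma)\ge\lambda$ from Lemma 4.1. Since $\lambda$ is the average over the flow lines, every flow line has $\mathcal C=\lambda$.

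Let $\psi(t,z)$ be the infimum of $\Phi_0(\gamma(0))+\mathcal S(\gamma)$ over paths on $[0,t]$ that end at $z$. This function is continuous, and (a) and (b) follow from the minimality of the flow lines.

Along a flow line, $\mathcal S$ is the integral of the closed form in (c). Also $\Phi_0'=u(0,\cdot)$ where $\rho(0,\cdot)>0$. This proves (c) on the union of the flow lines, and by continuity on all of $\Omega$. ∎

We can now define
$$
\Lambda=\begin{cases}
\operatorname{Re}V(x)-\int\log|x-s|\,d\mu(s)&\text{on }\mathsf X,\\[2pt]
\psi(t,z)+\frac12\operatorname{Re}(x^2-tf^2)&\text{on }\mathsf L,\\[2pt]
\lambda+\operatorname{Re}(xy-W(y))+\int\log|y-s|\,d\nu(s)&\text{on }\mathsf Y.
\end{cases} \tag{4.4}
$$
By (4.2) and Lemma 4.2, these are primitives of $\operatorname{Re}(y\,dx)$ that agree on the cuts. With $\Lambda(P^*)=\Lambda(P)$ they extend to a single-valued primitive on $\mathcal R\setminus\{\infty_1,\infty_2\}$, as announced in Section 1.5.

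We say that $P$ *lies over* $(t_0,z_0)\in S$ if $P$ is a limit of points of $\mathsf L$ whose images in $S$ tend to $(t_0,z_0)$.

**Lemma 4.3.** *Two points that lie over the same point of $S$ have the same values of $x$, $y$ and $\Lambda$.*

*Proof.* We may assume that $(t_0,z_0)\notin\Omega$, so that $f$ is real at the points in question. They belong to the finite set $\{x+t_0f=z_0\}$. Hence, inside a small neighborhood of $(t_0,z_0)$, a connected piece of a flow line stays close to just one of them.

Let $0<t_0<1$. If $P$ lies over $(t_0,z_0)$, then flow lines pass arbitrarily close to $(t_0,z_0)$ with slope close to $f(P)$ throughout the neighborhood. Flow lines do not cross. So all such $P$ have the same $f$, and hence the same $x$ and $y$. The values of $\Lambda$ agree by (4.4).

If $t_0=0$, these flow lines start on an $x$-cut. So $P$ is the unique boundary point of $\mathsf X$ with $x=z_0$. The case $t_0=1$ is symmetric. ∎

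## 5 Proof of Theorem 1.5

If one potential is quadratic, we integrate out the corresponding matrix and obtain a one matrix model. Its spectral curve is hyperelliptic, and the singular points are the endpoints where the density vanishes faster than a square root. These have exponents $2k+\frac12$, and every $k\ge1$ occurs [7, 19]. This settles the quadratic case and provides all $(2,4k+1)$ critical points. The $(3,5)$ critical point is provided by Theorem 1.6.

By Theorem 1.2 three things remain to be excluded:

- $(2,q)$ critical points with $q\equiv3\pmod4$,
- $(3,q)$ critical points with $q$ even,
- all singular points of type $(3,4)$.

As before we assume $x(P)=y(P)=0$.

### 5.1 Type $(2,q)$

Let $P$ be a $(2,q)$ critical point. It is a real point, because $P^*$ has the same values of $x,y,\Lambda$. By the table and the symmetries, we may assume that $x=\zeta^2$ and that the word is $\mathsf{XL}$, $\mathsf{XLY}$ or $\mathsf{XLYL}$. Write
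$$
y=h_0(x)+\zeta^qh_1(x),\qquad c=h_1(0)\ne0,
$$
with $h_0,h_1$ real analytic. The density is positive on the cut, so $c\sin(\pi q/2)>0$. It is therefore enough to prove that $c>0$.

*Step 1. The boundary of $\Omega$.* For the word $\mathsf{XL}$ we have $h_0'(0)=-\kappa<0$, and we put $t^*=1/(1+\kappa)$. For the other words we put $t^*=1$. We claim that $P$ lies over exactly the points of $\ell=[0,t^*]\times\{0\}$.

Across the first $\mathsf L$-sector, $t$ runs from $0$ to $t^*+o(1)$, so $P$ lies over all points of $\ell$. For the word $\mathsf{XL}$ we must also check that $t\le t^*+o(1)$ throughout the sector. We have $\operatorname{Im}h_0(x)=(\kappa+o(1))|\operatorname{Im}x|$. The term $\operatorname{Im}(\zeta^qh_1)$ is positive near the cut and is $o(|\operatorname{Im}x|)$ in the rest of the sector. This proves the claim.

By Lemma 4.3 and Definition 1.4, no other point lies over $\ell$. Near $\ell$, the boundary of $\Omega$ relative to $S$ therefore consists of $\ell$ and, if the word ends with $\mathsf L$, one further arc.

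This arc comes from the negative $\zeta$-axis and is given by $t=-dx/df$, $z=x+tf$. Its slope is $f$, and both $t$ and $f$ are strictly monotone in $\zeta$ near $0$. So it is the graph of a strictly convex or strictly concave function, tangent to $z=0$ at its endpoint $t^*$.

*Step 2. A segment outside $\Omega$.* Let $P_\pm$ be the points $\zeta=\pm\varepsilon$, with $\varepsilon>0$ small. Consider the segment
$$
\gamma(t)=\varepsilon^2+tf(P_-),\qquad 0\le t\le t_- .
$$
If the word is $\mathsf{XLY}$ we take $t_-=1$. Then $\gamma(1)=y(P_-)>0$, so $\gamma$ does not meet $\ell$.

Otherwise $\gamma$ is tangent to the arc of Step 1, and we let $t_-$ be the time of tangency. The tangent line meets the arc nowhere else. It meets $z=0$ at a time strictly between $t_-$ and $t^*$, so again $\gamma$ does not meet $\ell$.

In both cases $\gamma$ starts outside $\Omega$ and avoids $\partial\Omega$ for $t<t_-$. Hence $\rho=0$ on $\gamma$.

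*Step 3.* By Lemma 4.2 and (4.4),
$$
\Lambda(P_-)-\frac{\varepsilon^4}2+\frac{t_-}2f(P_-)^2\ \le\ \psi(t_-,\gamma(t_-))\ \le\ \Lambda(P_+)-\frac{\varepsilon^4}2+\frac{t_-}2f(P_-)^2 .
$$
Thus
$$
0\le\Lambda(P_+)-\Lambda(P_-)=\frac{4c}{q+2}\,\varepsilon^{q+2}(1+o(1)).
$$
So $c>0$, and $q\equiv1\pmod4$.

### 5.2 Type $(3,q)$ with $q$ even

By Section 3.2 the word is $\mathsf{XLY}$, with $x=\zeta^3$ and $y\sim-\kappa x$. The point $P$ lies over all of $\ell=[0,1]\times\{0\}$. So $\rho=0$ and $\psi=\Lambda(P)$ on $\ell$. The image of the $\mathsf L$-sector is connected and avoids $\ell$. Like the $x$-cut, it therefore lies in $z<0$.

Let $\gamma$ be the segment from $(0,\varepsilon)$ to $(t_1,0)$, with $\varepsilon>0$ small. Lemma 4.2 gives
$$
0\le\int_0^\varepsilon\xi(x)\,dx+\frac{1-t_1}{2t_1}\,\varepsilon^2+\frac{\pi^2}2\int_\gamma\rho^2\,dt. \tag{5.1}
$$
If $P$ is a critical point, then by Lemma 4.3 the last integral vanishes. For $t_1=1$, the inequality (5.1) then contradicts $\xi(x)\sim-\kappa x$.

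### 5.3 Type $(3,4)$

We keep the setting of Section 5.2 with $q=4$, but now other points $P'$ may lie over $\ell$. By Lemma 4.3 they have $x=y=0$. They are not on the boundary of $\mathsf X$ or $\mathsf Y$, so their word is $\mathsf L$. Each of them lies over a single point $(t',0)$ with $0<t'<1$.

The sector at $P$ already contains an arc on which $x+t'f$ is negative. By Proposition 2.3(b), $x+t'f$ therefore has order exactly two at $P'$, and it is positive on the arc that leaves $P'$ in $\mathsf L$. Solving (4.1) near $P'$, we find that on the corresponding part of $\Omega$
$$
z\ge C^{-1}(t-t')^2,\qquad \rho^2\le Cz. \tag{5.2}
$$

There is at most one such time $t'$. Suppose that $t'<t''$ were two of them, and let $\alpha$ decrease to the value of $H$ on $\ell$. Then $Q(t',\alpha)$ and $Q(t'',\alpha)$ tend to $0$. By Lemma 4.2(a), the action $\mathcal S$ of the flow line on $[t',t'']$ tends to zero. So $Q(t,\alpha)$ decreases to $0$ for every $t\in[t',t'']$. This is impossible, since $\Omega$ approaches $\ell$ from the side $z>0$ at only finitely many times.

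Let $t^*=1/(1+\kappa)$. Interchanging the two matrices if necessary, we may assume that there is no such $t'$ with $t'<t^*$. Take $t_1=t^*$ in (5.1). By (5.2) the last integral is $O(\varepsilon^3)$. By (3.2) we have $\xi(x)=-\kappa x+cx^{4/3}+\cdots$ with $c<0$. So (5.1) becomes
$$
0\le\tfrac37\,c\,\varepsilon^{7/3}(1+o(1)),
$$
a contradiction. This completes the proof of Theorem 1.5. ∎

## 6 Proof of Theorem 1.6

We replace $\tau M_2$ by $M_2$, so that the coupling is one and the second potential is $W(y/\tau)$. We construct a flow from an explicit curve and then show that it minimizes $J$.

### 6.1 The curve

For $w$ in the upper half plane put
$$
x=\frac{(w+1)^{3/2}(w+c)^{1/2}}{w^{3/2}},\qquad y=\tau wx,\qquad Z_t=(1-t)x+ty. \tag{6.1}
$$
Expanding at $w=\infty$ and at $w=0$, and using $3\tau(1+c)=1$, we find
$$
y=V'(x)-\frac1x+O(x^{-3}),\qquad x=\frac{d}{dy}W(y/\tau)-\frac1y+O(y^{-3}), \tag{6.2}
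$$
respectively. For $0\le t\le1$ the function
$$
\frac{d\log Z_t}{d\log w}=\frac32\,\frac w{w+1}+\frac12\,\frac w{w+c}+\frac{t\tau w}{1-t+t\tau w}-\frac32
$$
has positive imaginary part. Since $\log w$ ranges over a convex strip, $\log Z_t$ is univalent.

On the real line $\arg Z_t$ is piecewise constant with values in $\frac\pi2\mathbb Z$. It is zero for $w>0$, at most zero for $-1<w<0$, and at least $\pi/2$ for $w<-1$. So the image of $\log Z_t$ contains the strip $0<\operatorname{Im}\log Z_t<\pi/2$.

We obtain an inverse function $w(t,z)$ for $z$ in the first quadrant. It solves an algebraic equation and stays away from $0$ and $\infty$ for bounded $z$. It therefore extends continuously to the closed quadrant, jointly in $(t,z)$, with $w(t,0)=-1$.

For real $z\ge0$ define
$$
f(t,z)=y-x=z\,\frac{\tau w-1}{1-t+t\tau w},\qquad w=w(t,z),
$$
and put $f(t,-z)=-\overline{f(t,z)}$. Then $f=u+i\pi\rho$ is continuous on $S$, and $\rho$ is non-negative with compact support. By (4.2) the form $f\,dz-\frac12f^2dt$ is closed. So $(\rho,u)$ satisfies the continuity equation, and there is a $C^1$ function $\psi$ on $S$, even in $z$, with
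$$
\partial_z\psi=u,\qquad \partial_t\psi=\tfrac12(\pi^2\rho^2-u^2). \tag{6.3}
$$
Let $\Phi_0,\Phi_1$ be defined as in Section 4.3, with $\rho_0,\rho_1$ in place of $\mu,\nu$.

### 6.2 The endpoints

At $t=0$, the function $y$ is purely imaginary on the imaginary $x$-axis. By reflection it extends to an odd analytic function of $x$ off the support of $\rho_0$. By (6.2) this function is $V'$ minus the Cauchy transform of $\rho_0$, and $\rho_0$ has mass one. So we can normalize $\psi$ by $\psi(0,\cdot)=\Phi_0$.

At $t=1$, the image of $\log y$ also contains the strip $-\pi/2<\operatorname{Im}\log y<0$. Let $\tilde w(y)$ be the inverse function on the fourth quadrant. In the same way, $y/(\tau\tilde w)$ is the derivative of the second potential minus the Cauchy transform of $\rho_1$. Hence for $y>0$, with $w=w(1,y)$,
$$
\frac d{dy}\big(\psi(1,y)+\Phi_1(y)\big)=\frac y\tau\operatorname{Re}\Big(\frac1{\tilde w}-\frac1w\Big). \tag{6.4}
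$$

Let $b_1$ be the maximum of $y$ for $w\in[-1,-c]$, and let $b_2$ be its minimum for $w>0$. Then $b_1<\tau<b_2$, and there are three ranges.

- For $b_1<y<b_2$ the values $w=\tilde w$ are non-real. This is the positive half of the support of $\rho_1$, and (6.4) vanishes there.
- For $y>b_2$ we have $0<\tilde w<w$, and (6.4) is positive.
- For $0<y<b_1$ we have $-1<w<\tilde w<-c$, and (6.4) is negative.

By evenness, $\psi(1,\cdot)+\Phi_1$ attains its minimum at every point of the support of $\rho_1$.

### 6.3 Conclusion of the proof

Let $(\tilde\rho,\tilde u)$ be the minimizer of $J$. We use the convexity of the logarithmic energy and of $\rho^3$, together with the inequality $\frac12\tilde u^2\ge u\tilde u-\frac12u^2$. By (6.3) and the two continuity equations, this gives
$$
J(\tilde\rho,\tilde u)-J(\rho,u)\ge\int\big(\Phi_0-\psi(0,\cdot)\big)\,d(\tilde\rho_0-\rho_0)+\int\big(\Phi_1+\psi(1,\cdot)\big)\,d(\tilde\rho_1-\rho_1)\ge0 .
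$$
By uniqueness, $(\rho,u)$ is the minimizer. Thus $\mu=\rho_0$, and (6.1) is the spectral curve. For $x>0$ the density of $\mu$ is $\frac\tau\pi x\operatorname{Im}w(0,x)$.

Let $c<1$. In the local coordinate $(w+1)^{1/2}$, the function $x$ has order three and $y+\tau x=\tau(w+1)x$ has order five. So $w=-1$ is a singular point of type $(3,5)$. The only other point with $x=y=0$ is $w=-c$. The values of $\Lambda$ at the two points differ, up to sign, by the integral of (6.4) over $(0,b_1)$, which is not zero. Hence we have a $(3,5)$ critical point. As $x\downarrow0$ we have $w+1\sim Ce^{2\pi i/3}x^{2/3}$ with $C>0$, which gives the exponent $\frac53$.

Let $c=1$. Then $\sqrt w$ is a global coordinate on $\mathcal R$. At the points $\sqrt w=\pm i$, the functions $x$ and $y+\tau x$ have orders two and three. As $x\downarrow0$ we have $w+1\sim e^{3\pi i/4}x^{1/2}$, which gives the exponent $\frac32$. ∎
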